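\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\lc}{lc}

\title[Mixed character sums for all smooth moduli]{Mixed incomplete character sums of rational functions for all smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\chi$ be a character mod $q$ and let $f,g$ be rational functions. Cochrane, Granville and Zheng bounded sums of $\chi(f(n))e(g(n)/q)$ over intervals of length $N\geq q^\delta$, provided that the prime \emph{powers} dividing $q$ are small and that $q$ avoids certain primes. We show that only the sizes of the prime factors matter: the largest may be up to $N^{2-\epsilon}$, and the others, with any multiplicities, up to $N^{1-\epsilon}$. Our bound is uniform in $\delta$, and has Vinogradov--Korobov strength whenever $\prod_{p|q}p\leq N^{1-\epsilon}$. For Dirichlet characters we also reach the Burgess range $N>p^{1/4+\epsilon}$ when $q$ is a prime $p$ times a large smooth number.
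\end{abstract}

\maketitle

\section{Introduction}
Graham and Ringrose \cite{GR}, using Heath-Brown's $q$-analogue of van der Corput's method \cite{HB}, found cancellation in character sums of length $N=q^\delta$ when $q$ is squarefree with only very small prime factors. Another line of work, begun by Postnikov \cite{Po} and continued by Gallagher \cite{Ga} and Iwaniec \cite{Iw}, treats moduli made of high powers of primes. Chang \cite{Ch} combined the two for primitive characters, assuming that $N>p^{1000}$ for all primes $p|q$.

Cochrane, Granville and Zheng \cite[Theorem 1]{CGZ} recently obtained a power saving for the mixed sums
\[
\sum_{n\in I}\chi(f(n))\,e\Big(\frac{g(n)}q\Big),\qquad f,g\in\Q(x),
\]
over intervals of length $N\geq y^{1+\epsilon}$, where $y=q^\delta$. They assume that every prime power dividing $q$ is at most $y$, except perhaps for one prime up to $y^2$. They also assume that $q$ is coprime to an integer $\mathcal M(f,g,\delta)$; otherwise their saving involves only the part of $q$ coprime to $\mathcal M$. They suggest that $\mathcal M$ should not be needed.

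\subsection{New results for smooth moduli}
We remove both $\mathcal M$ and the restriction on prime powers. Let $P_1\geq P_2\geq\cdots$ be the prime factors of $q$, repeated according to multiplicity and padded with $1$'s, and put
\[
P^*(q):=\max\{P_1^{1/2},P_2\}.
\]
As in \cite{CGZ}, let $r_f$ be the largest $r$ for which $f$ is a constant times an $r$th power in $\Q(x)$. Let $q'$ be the conductor of $\chi^{r_f}$, with $q'=1$ if $f$ is constant.

\begin{theorem}\label{thm:main}
Fix $\delta,\epsilon>0$ and $f,g\in\Q(x)$ with $f\neq0$. There exists $\eta>0$ such that for every character $\chi$ mod $q$, and every interval $I$ of length $N$ with
\[
q^\delta\leq N\leq q\qquad\text{and}\qquad P^*(q)\leq N^{1-\epsilon},
\]
we have
\[
\sum_{n\in I}\chi(f(n))\,e\Big(\frac{g(n)}q\Big)\ll N/q^\eta,
\]
unless $g$ is a polynomial with $N^{\deg g}<q^{1+\epsilon}$, when the bound is $\ll N/(q')^\eta$. Both $\eta$ and the implicit constants depend only on $f,g,\delta,\epsilon$.
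\end{theorem}

This contains \cite[Theorem 1]{CGZ}, and applies to every $N^{1-\epsilon}$-smooth modulus up to $N^{1/\delta}$. The exception is needed, since $\sum_{n\leq N}e(n^k/q)\sim N$ when $N^k=o(q)$.

\begin{corollary}\label{cor:char}
Under the hypotheses of Theorem \ref{thm:main}, every non-principal $\chi$ mod $q$ satisfies $\sum_{n\in I}\chi(n)\ll N^{1-\eta}$ for some $\eta=\eta(\delta,\epsilon)>0$.
\end{corollary}

\subsection{Very short intervals}
Theorem \ref{thm:main} rests on a bound that is uniform in $\delta$. Let $\rad(q)=\prod_{p|q}p$ and
\[
u:=\max\Big\{1,\frac{\log q}{\log N}\Big\},\qquad K:=\sum_{p^m\|q}\frac{\log p}{\log N}\,\log 2m,\qquad \Lambda:=2ue^K.
\]
Note that $K\leq u$. Let $q^*=q'$ if $g$ is a polynomial, and $q^*=q$ otherwise.

\begin{theorem}\label{thm:unif}
Fix $\epsilon>0$, $d_0\geq0$ and $f,g\in\Q(x)$ with $f\ne0$. There is a constant $C$ with the following property. Let $\chi$ be a character mod $q$, let $(\lambda,q)=1$, let $\phi\in\mathbb R[x]$ have degree at most $d_0$, and let $I$ have length $N\geq2$. Then
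\begin{equation}\label{eq:unif}
\sum_{n\in I}\chi(f(n))\,e\Big(\frac{\lambda g(n)}q+\phi(n)\Big)\ll \frac N{\min\{N,q^*\}^{\eta}}
\end{equation}
holds
\begin{enumerate}
\item[(a)] with $\eta=\Lambda^{-C}$ if $P^*(q)\leq N^{1-\epsilon}$;
\item[(b)] with $\eta=1/(Cu^2)$ if $\rad(q)\leq N^{1-\epsilon}$.
\end{enumerate}
Both $C$ and the implicit constant depend only on $f,g,\epsilon,d_0$.
\end{theorem}

\begin{corollary}\label{cor:range}
There exists $c=c(f,g,\epsilon,d_0)>0$ such that if $P^*(q)\leq N^{1-\epsilon}$, $N\leq q^*$, $q\geq3$ and
\[
\log N\geq(\log q)^{1-c}+\frac{\log \rad(q)}{c\log\log q}\,\log\Big(\frac{2\log q}{\log\rad(q)}\Big),
\]
then the sum in \eqref{eq:unif} is $\ll N\exp(-(\log N)^{1-\epsilon})$.
\end{corollary}

The method of \cite{CGZ} needs $\log N\gg\log q/\log\log q$. Up to the values of the constants, the range in Corollary \ref{cor:range} is that of \cite[Theorem 5]{Ch}, where $f(x)=x$, $g=0$ and $N>P_1^{1000}$.

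If $N\leq q^*$ then (b) saves $\exp(c(\log N)^3/(\log q)^2)$. Banks and Shparlinski \cite{BS} obtained such a saving for $f(x)=x$, $g=0$, when $N$ exceeds a large power of $\rad(q)$ and the exponents in $q$ are of comparable size. Korolev \cite{Ko} obtained it for Kloosterman sums when $N\geq\rad(q)^{2+\epsilon}$.

If $q$ is $p$, $p^2$, or $p_1p_2$ with $p_1\asymp p_2$, then $P^*(q)\asymp q^{1/2}$. Lowering either exponent in the definition of $P^*$ would therefore break the P\'olya--Vinogradov barrier for all $f$ and $g$ at such moduli. We do not achieve this. Also, for squarefree $q$ our $\eta$ is still exponentially small in $1/\delta$.

\subsection{Dirichlet characters and the Burgess range}
For $f(x)=x$ we can go below $P^*(q)$.

\begin{theorem}\label{thm:burgess}
Fix $\delta,\epsilon>0$ and $d_0\geq 0$. There exists $\eta>0$ with the following property. Let $\chi$ be primitive mod $q=Qr$, where $(Q,r)=1$, $Q$ is squarefree, and $r$ is $y$-smooth for some $y\geq1$. If $q^\delta\leq N\leq q$ and
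\[
\max\{y,\,Q^{1/4}y^{1/2}\}\leq N^{1-\epsilon},
\]
then $\sum_{n\in I}\chi(n)e(\phi(n))\ll N^{1-\eta}$ for all intervals $I$ of length $N$ and all $\phi\in\mathbb R[x]$ of degree at most $d_0$.
\end{theorem}

For example, let $q=pr$, where $r\leq p^{A}$ is $p^{o(1)}$-smooth. Then $N\geq p^{1/4+\epsilon}$ suffices, whereas \cite{CGZ} needs $N\geq p^{1/2+\epsilon}$ and Burgess's theorem \cite{Bu} needs at least $N\geq (pr)^{1/4+\epsilon}$.

All our intervals are arbitrary. For $\sum_{n\leq N}\chi(n)$, the zero-free half-plane announced in \cite{OA} gives cancellation for all $q$ once $N\geq q^\delta$, so we draw no consequences for $L$-functions.

\subsection{The method}
As in \cite{GR,CGZ}, we keep one factor $Q$ of $q$ and remove the rest by differencing. A large prime power has no short period, but by Postnikov's formula it gives a polynomial phase along short progressions. We remove such phases with a high moment and a net of polynomials, an idea from \cite[Section 4]{Ch} (see also \cite{HP}). We keep the differencing parameters tiny, so that it is enough to work with one choice of them.

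It remains to show that the differenced function is still non-degenerate. Proposition \ref{prop:content} does this at every prime, however small, by expanding at infinity. This is why $\mathcal M$ disappears, and why we do not need the complete sums mod $p^m$ of \cite{CGZ,CG}.

\subsection*{Notation}
Write $h=h_+/h_-$ with $h_\pm$ coprime in $\Z[x]$, and $\deg h=\max\deg h_\pm$. Put $\chi(f(n))=\chi(f_+(n))\overline{\chi(f_-(n))}$. A rational number $x$ with denominator coprime to $q$ is reduced mod $q$ in $e(x/q)$, and $e(g(n)/q)=0$ if $(g_-(n),q)>1$.

An interval of length $N$ consists of $N$ consecutive integers. The symbol $\E$ denotes an average, and $\E_Ia=\frac1N\sum_{n\in I}a(n)$. If $|a|\leq1$ then shifting $I$ by $t$ changes $\E_Ia$ by at most $2|t|/N$.

We write $F^{[j]}=F^{(j)}/j!$, and $\cont A$ and $\lc A$ for the content and leading coefficient of a polynomial. We may assume that $\epsilon\leq\frac1{10}$ and that $N$ is large. Implicit constants may depend on $f,g,\epsilon,d_0$, and on $\delta$ where it occurs.

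\section{Counting solutions to congruences}
The following standard argument (compare \cite{KS}) is enough for us.

\begin{lemma}\label{lem:count}
Let $A\in\Z[x]$ have degree at most $\Delta$, where $\Delta\geq1$, and suppose that $(r,\cont A)\leq Z$. In any interval of length $N\geq r$, the proportion of $n$ with $r|A(n)$ is at most $2\Delta(Z/r)^{1/\Delta^2}$.
\end{lemma}

\begin{proof}
If $n_0<\dots<n_\Delta$ are solutions then, by Cramer's rule, $r/(r,\cont A)$ divides $\prod_{i<j}(n_j-n_i)$. Hence $n_\Delta-n_0\geq W:=(r/Z)^{1/\Delta^2}$. So there are at most $\Delta(N/W+1)\leq2\Delta N/W$ solutions.
\end{proof}

\section{From character values to polynomial phases}
Let $\chi$ be a character mod $Q$ and $(\lambda,Q)=1$. We call
\[
a_Q(n)=\chi(f(n))\,e(\lambda g(n)/Q)
\]
\emph{non-degenerate} if either
\begin{enumerate}
\item[(I)] $g$ is not a polynomial; or
\item[(II)] $g=0$, $f$ is non-constant, $r_f=1$ and $\chi$ is primitive.
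\end{enumerate}
From now on $a_Q$ denotes such a function. If $Q=Q_1Q_2$ with $(Q_1,Q_2)=1$, then $a_Q=a_{Q_1}a_{Q_2}$ by the Chinese Remainder Theorem, with both factors non-degenerate. Put
\[
D=2(\deg f+\deg g),\qquad B_0=f_+f_-g_-^2 .
\]
Then $a_Q(n)\neq0$ exactly when $(B_0(n),Q)=1$. The polynomials $B_0$, $B_0g'$ and $B_0f'/f$ lie in $\Z[x]$ and have degree at most $D$.

\begin{lemma}[Postnikov's formula]\label{lem:post}
There is an integer $C_\chi$, coprime to $Q$ if $\chi$ is primitive, for which $G:=\lambda g'+C_\chi f'/f$ has the following property. Suppose that $\rad(Q)|w$, that $4|w$ if $Q$ is even, and that $a_Q(n)\ne0$. Then for all integers $h$,
\[
a_Q(n+wh)=a_Q(n)\,e\Big(\frac1Q\sum_{j\geq1}\frac{w^j}jG^{[j-1]}(n)h^j\Big).
\]
Each term of the sum has denominator coprime to $Q$, and vanishes mod $Q$ if $j>2\max_{p|Q}v_p(Q)/v_p(w)$.
\end{lemma}

\begin{proof}
By the Chinese Remainder Theorem we may take $Q=p^m$. Let $\mathbf p=p$ if $p$ is odd, and $\mathbf p=4$ if $p=2$. The $p$-adic logarithm is an isomorphism $1+\mathbf p\Z_p\to\mathbf p\Z_p$, so $\chi(x)=e(C_\chi\log x/p^m)$ on $1+\mathbf p\Z_p$ for some integer $C_\chi$. If $p^m\leq\mathbf p$ we may take $C_\chi=1$. Otherwise $p|C_\chi$ would make $\chi$ trivial on $1+p^{m-1}\Z_p$, and so imprimitive.

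Now expand $\lambda(g(n+z)-g(n))+C_\chi\log(f(n+z)/f(n))$ in powers of $z=wh$. Its derivative in $z$ is $G(n+z)$, which gives the formula. Finally $B_0^{j}G^{[j-1]}\in\Z[x]$, and $v_p(w^j/j)\geq jv_p(w)/2$.
\end{proof}

We say that $b:\Z\to\mathbb C$ has \emph{type $(w,d)$} if $|b|\leq1$ and, for each $n$, there is a real polynomial $\phi_n$ of degree at most $d$ with $\phi_n(0)=0$ such that
\[
b(n+wh)=b(n)e(\phi_n(h))\qquad(h\in\Z).
\]
Type $(w,0)$ means period $w$. Functions of type $(w,d)$ are closed under products, conjugation and substitutions $n\mapsto n_0+vn$. They also have type $(w',d')$ whenever $w|w'$ and $d\leq d'$.

\begin{corollary}\label{cor:type}
Let $U=\lceil4u/\epsilon\rceil$. For $p^m\|q$ let $d_p=2\min\{m,U\}$ and $w_p=p^{\lceil m/U\rceil}$, doubled if $p=2$. Then $a_{p^m}$ has type $(w_p,d_p)$. Moreover $w_p\leq\max\{p,N^\epsilon\}$ and
\[
\sum_{p|q}\log w_p\,\log(d_p+2)\ll\log N\,\log\Lambda .
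\]
\end{corollary}

\begin{proof}
The type is given by Lemma \ref{lem:post}. If $m>U$ then $w_p\leq2q^{2/U}\leq N^\epsilon$. Since $w_p\leq p^{1+m/U}$ for odd $p$, and $w_2\le 2^{2+m/U}$, the sum is $\ll K\log N+U^{-1}\log q\,\log2U$.
\end{proof}

Let $\Gamma_1$ be $g'$ minus its polynomial part, and let $\Gamma_2=f'/f$. The poles of $\Gamma_2$ are simple and those of $\Gamma_1$ are not. So one of the following holds:
\begin{enumerate}
\item[($\alpha$)] exactly one $\Gamma_i$ is non-zero, and its coefficient ($\lambda$ or $C_\chi$) in $G$ is coprime to $Q$;
\item[($\beta$)] $\Gamma_1$ and $\Gamma_2$ are linearly independent over $\Q$.
\end{enumerate}
Suppose that $A_1,A_2\in\Z[x]$, and that $t|Q$ divides every coefficient of $\lambda A_1+C_\chi A_2$. As $(\lambda,Q)=1$, Cramer's rule shows that
\begin{equation}\label{eq:minor}
t\text{ divides every $2\times2$ minor of the coefficient matrix of }A_1,A_2.
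\end{equation}

The next lemma is needed only for Theorem \ref{thm:unif}(b).

\begin{lemma}\label{lem:consec}
Suppose that $a_Q(n)\ne0$ and $j>D$. If $t|Q$ and $G^{[i]}(n)\equiv0\pmod t$ for $j\leq i<j+D$, then $t\leq e^{O(j)}$.
\end{lemma}

\begin{proof}
Let $A_0=B_0G$ and compare coefficients in
\[
B_0(n+z)\sum_{i\geq0}G^{[i]}(n)z^i=A_0(n+z).
\]
As $B_0(n)$ is a unit mod $t$, induction gives $G^{[i]}(n)\equiv0\pmod t$ for all $i\geq j$. Therefore $A_0=B_0W+tW_1$ with $W,W_1\in\Z[x]$ and $\deg W_1\leq\deg B_0+j$.

Let $b=\lc B_0$. The remainder of $b^{j+1}W_1$ on division by $B_0$ lies in $\Z[x]$. Taking remainders, we find that $t$ divides every coefficient of $\lambda A_1+C_\chi A_2$, where $A_i=b^{j+1}B_0\Gamma_i\in\Z[x]$. In case ($\alpha$), $t$ divides $b^{j+1}$ times a fixed non-zero integer. In case ($\beta$), $t$ divides $b^{2j+2}$ times a fixed non-zero integer, by \eqref{eq:minor}.
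\end{proof}

\section{The difference functions}
A \emph{step} is a pair $(w,\mathbf h)$, where $w$ is a positive integer and $\mathbf h=(h_1,\dots,h_{2s})$ is a tuple of positive integers in which some entry occurs only once. It acts additively and multiplicatively by
\[
F(x)\mapsto\sum_{\nu=1}^{2s}(-1)^\nu F(x+wh_\nu),\qquad
c(n)\mapsto\prod_{\nu\text{ even}}c(n+wh_\nu)\prod_{\nu\text{ odd}}\overline{c(n+wh_\nu)}.
\]
A \emph{scheme} $\D$ is a composition of steps $(w_i,\mathbf h_i)$, $1\leq i\leq k$, where $\mathbf h_i$ has $2s_i$ entries. We write $\D F$ and $c^\D$ for its two actions. Thus $\D F=\sum_\beta\pm F(x+\beta)$, a sum over $L=\prod_i2s_i$ integer shifts $\beta$, with repetitions.

We call $L$ the \emph{length} of $\D$ and $\prod_i(\max\mathbf h_i)^{s_i}$ its \emph{size}. The scheme is \emph{coprime to $Q$} if every $w_i$ is. It is \emph{plain} if every $s_i=1$, and then we put $\Pi=\prod_i(h_{i,2}-h_{i,1})\neq0$. In this section $\D$ has length $L$ and size at most $Y$.

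\subsection{Modulo primes}
We use Weil's bound in the following form \cite{We,CP}. Let $\chi$ be a character mod $p$ and $F_1,F_2\in\mathbb F_p(x)$ with $F_1\ne0$. Suppose that $F_2$ has a pole of order prime to $p$, or that $F_1$ has a zero or pole whose order is not a multiple of the order of $\chi$. Then
\begin{equation}\label{eq:weil}
\sum_{n \bmod p}\chi(F_1(n))e(F_2(n)/p)\ll(\deg F_1+\deg F_2)\sqrt p .
\end{equation}

\begin{lemma}\label{lem:gap}
Let $\D$ be coprime to the prime $p$, and suppose that
\begin{equation}\label{eq:goodp}
p>DLY,\qquad\text{or}\qquad \D\text{ is plain},\ p>DL\text{ and }p\nmid\Pi .
\end{equation}
If $E$ is a function from $\overline{\mathbb F}_p$ to a field, whose support has between $1$ and $D$ points, then $\D E$ is not identically zero.
\end{lemma}

\begin{proof}
At every stage the support has at most $DL$ points, so it suffices to treat one step. Up to translation, a step has the form
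\[
E\mapsto\sum_{h=0}^HR_hE(x+vh)\qquad\text{with } R_0\neq0,\quad p\nmid v,\quad DLH<p.
\]
In the first case of \eqref{eq:goodp} take $v=w_i$ and $H\le Y$; the entry that occurs only once gives a coefficient $\pm1$, so the coefficients do not all vanish. In the second case take $v=w_i(h_{i,2}-h_{i,1})$ and $H=1$.

Some point $x$ of the support has $x+v,\dots,x+Hv$ all outside the support. Otherwise a coset of $\mathbb F_p$ would contain at least $p/H$ points of the support. At this $x$ the new function equals $R_0E(x)\neq0$.
\end{proof}

\begin{prop}\label{prop:prime}
Let the prime $p$ be large in terms of $f$ and $g$, let $\D$ be coprime to $p$, and assume \eqref{eq:goodp}. Then, for all integers $b$,
\[
\sum_{n\bmod p}a_p^\D(n)e(bn/p)\ll L\sqrt p .
\]
\end{prop}

\begin{proof}
Outside $O(L)$ residues, $a_p^\D(n)=\chi(f^*(n))e(\lambda\D g(n)/p)$, where $f^*=\prod_\beta f(x+\beta)^{\pm1}$.

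In case (I), $g$ mod $p$ has a finite pole. Let $\sigma<p$ be the largest order of such a pole, and let $E(\alpha)$ be the coefficient of $(x-\alpha)^{-\sigma}$ in the partial fraction expansion of $g$. The corresponding function for $\D g$ is $\D E$. By Lemma \ref{lem:gap}, $\lambda\D g+bx$ has a pole of order $\sigma$.

In case (II), choose a prime $\ell$ dividing the order of $\chi$, and let $E(\alpha)=\operatorname{ord}_\alpha f\bmod\ell$. For large $p$ these orders have greatest common divisor $r_f=1$, so $E\neq0$. By Lemma \ref{lem:gap}, $f^*$ has a zero or pole of order prime to $\ell$.

In both cases \eqref{eq:weil} applies.
\end{proof}

\subsection{Modulo prime powers}
The following is the key algebraic fact. It holds whichever primes divide $Q$.

\begin{prop}\label{prop:content}
Let $\D$ be coprime to $Q$ and have $k>D$ steps. Let $G$ be as in Lemma \ref{lem:post}, let $j\geq1$, and put $B=\prod_\beta B_0(x+\beta)^j$. Then $\D G^{[j-1]}=A/B$ with $A\in\Z[x]$ and
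\[
\deg A<\deg B\leq DLj,\qquad (Q,\cont A)\leq Y^2e^{O(L^2j^2)} .
\]
\end{prop}

\begin{proof}
Let $\kappa_i$ be the least exponent for which $\mu_i:=\sum_\nu(-1)^\nu h_{i,\nu}^{\kappa_i}\neq0$. Then $1\leq\kappa_i\leq s_i$. Indeed, otherwise Newton's identities would show that the entries of odd and of even index form the same multiset. Hence $\kappa:=\sum_i\kappa_i$ satisfies $D<\kappa\leq L$, and $\prod_i|\mu_i|\leq LY$.

On Laurent series at infinity, Taylor's formula gives
\[
\D=\Big(\prod_i\frac{\mu_iw_i^{\kappa_i}}{\kappa_i!}\Big)\frac{d^\kappa}{dx^\kappa}+\text{higher derivatives}.
\]
So $\D$ kills the polynomial part of $g'$. Moreover, if $\Gamma\sim\gamma x^{-\sigma}$ with $\sigma\geq1$, then
\begin{equation}\label{eq:lead}
\D\Gamma^{[j-1]}\sim\pm\gamma\,\frac{(\sigma+\kappa+j-2)!}{(\sigma-1)!\,(j-1)!\prod_i\kappa_i!}\,\Big(\prod_i\mu_iw_i^{\kappa_i}\Big)x^{-\sigma-\kappa-j+1}.
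\end{equation}
The ratio of factorials is a multinomial coefficient. Now $A=\lambda A_1+C_\chi A_2$, where $A_i=B\,\D\Gamma_i^{[j-1]}\in\Z[x]$, and so $\deg A<\deg B$.

Let $t=(Q,\cont A)$. In case ($\alpha$), $t$ divides the leading coefficient of the non-zero $A_i$. In case ($\beta$), fix $\theta\in\Q$ so that $\Gamma_1-\theta\Gamma_2$ and $\Gamma_2$ have different orders at infinity. By \eqref{eq:lead}, $A_1-\theta A_2$ and $A_2$ have different degrees. The minor formed from the coefficients in these two degrees is $\pm\lc(A_1-\theta A_2)\lc(A_2)$, and $t$ divides it by \eqref{eq:minor}.

Each of these leading coefficients is $\lc B=(\lc B_0)^{Lj}$ times a coefficient as in \eqref{eq:lead}, with $\gamma$ and $\sigma$ depending only on $f$ and $g$. Since $t$ is coprime to the $w_i$, we conclude that
\[
t\ll\big(|\lc B_0|^{Lj}\,(L+j+O(1))!\;LY\big)^2. \qedhere
\]
\end{proof}

\section{Inequalities for 1-bounded functions}
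\subsection{Removing one factor}

\begin{lemma}\label{lem:step}
Let $b$ have type $(w,d)$, let $|c|\leq1$, and put $s=2d(d+1)+1$. Let $X\geq8s^2$ be an integer with $8wX^7\leq N$. If $|\E_I\,bc|\geq1/X$, then there is a step $\D=(w,\mathbf h)$ with $\mathbf h\in[1,X^6]^{2s}$ for which $|\E_I\,c^\D|\geq X^{-6s}$.
\end{lemma}

\begin{proof}
Let $H=X^6$. Shifting by $wh$ for $1\leq h\leq H$ gives
\[
\E_{n\in I}\big|\E_{h\leq H}\,e(\phi_n(h))c(n+wh)\big|\geq\frac3{4X}.
\]
Let $\mathcal P$ be the set of polynomials of degree at most $d$, without constant term, whose coefficients are multiples of $H^{-d-1}$ in $[0,1)$. Then $|\mathcal P|=H^{d(d+1)}\leq X^{3s}$. Replacing each $\phi_n$ by a suitable member of $\mathcal P$ costs at most $2\pi d/H\leq1/(4X)$. By H\"older's inequality,
\[
(2X)^{-2s}\leq\sum_{\varphi\in\mathcal P}\E_{n\in I}\big|\E_{h\leq H}\,e(\varphi(h))c(n+wh)\big|^{2s}\leq X^{3s}\,\E_{\mathbf h\in[1,H]^{2s}}\big|\E_I\,c^{(w,\mathbf h)}\big|.
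\]
A tuple in which every entry is repeated takes at most $s$ values. The proportion of such tuples is at most $(s^2/H)^s\leq\frac124^{-s}X^{-5s}$. So some other tuple has $|\E_Ic^{(w,\mathbf h)}|\geq\frac124^{-s}X^{-5s}\geq X^{-6s}$.
\end{proof}

\subsection{Removing all factors but one}

\begin{prop}\label{prop:elim}
Let $a=c\,e(\phi)\,b_1\cdots b_k$, where $|c|\leq1$, $b_i$ has type $(w_i,d_i)$, and $\phi$ is a real polynomial. Let $y\geq1$ and $k_0\geq1$ satisfy $w_i\leq y$ and $\deg\phi\leq k_0$. Put
\[
s_i=2d_i(d_i+1)+1,\qquad L=2^{k_0}\prod_i2s_i .
\]
Let $X\geq8L^2$ be an integer, put $Y=X^{L^4}$, and suppose that $8yY\leq N$.

If $|\E_Ia|\geq1/X$, then $|\E_I\,c^\D|\geq1/Y$ for some scheme $\D$ of length $L$ and size at most $Y$. It consists of $k_0$ plain steps with $w=1$, followed by one step with parameters $w_i,s_i$ for each $i$. It belongs to a set of at most $Y^2$ schemes that depends only on $X$, $k_0$ and the $(w_i,d_i)$.
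\end{prop}

\begin{proof}
Apply Lemma \ref{lem:step} $k_0$ times with $b=1$, $w=1$ and $d=0$. This turns $e(\phi)$ into a constant. Then apply it once for each $b_i$; the earlier steps do not change the type of $b_i$.

Renumber the steps $1,\dots,k'$. Step $i$ uses the parameter $X_{i-1}$, where $X_0=X$ and $X_i=X_{i-1}^{6s_i}$, and its entries are at most $X_{i-1}^6$. As $L\geq2^{k'}$, we have
\[
\prod_{i=1}^{k'}X_i\leq X_{k'}^2=X^{2\cdot3^{k'}L}\leq Y .
\]
This bounds the size and the number of schemes. It also gives $X_{i-1}^7\leq Y$, so the lemma applies at each step.
\end{proof}

To keep $L$ small we combine factors before removing them.

\begin{lemma}\label{lem:group}
Suppose that finitely many functions have types $(w_p,d_p)$, with each $w_p\leq y$, where $y>1$. Their product can be written as $b_1\cdots b_k$, where $b_i$ has type $(w_i,d_i)$, each $w_i\leq y$ is a product of some of the $w_p$, each $d_i$ is one of the $d_p$, and
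\[
\sum_i\log2s_i\ll\max_p\log(d_p+2)+\sum_p\frac{\log w_p}{\log y}\log(d_p+2).
\]
The grouping depends only on $y$ and the $(w_p,d_p)$.
\end{lemma}

\begin{proof}
Order the functions by decreasing $d_p$, and divide them greedily into consecutive blocks with $\prod w_p\leq y$. Let $d_i$ be the largest $d_p$ in block $i$. For $i\geq3$ we have $w_{i-2}w_{i-1}>y$, and $d_p\geq d_i$ throughout blocks $i-2$ and $i-1$. So $\log(d_i+2)$ is at most the contribution of these two blocks to the last sum. Finally $2s_i\leq(d_i+2)^4$.
\end{proof}

\subsection{Double Weyl sums}
Let $J$ be the number of solutions in $[1,H]$ to $\sum_{i\leq s}(x_i^j-x_{s+i}^j)=0$, $1\leq j\leq d$. For $s=d\tau$, Vinogradov's mean value theorem, in the explicit form of \cite[Ch.~VI, \S1]{Ka} (quoted in \cite[Lemma 4]{Ko}), states that
\[
J\leq s^{6s}(2d)^{4(d+1)s}H^{2s-\frac12d(d+1)(1-(1-1/d)^\tau)} .
\]
Define $\Phi_M(\alpha)=\E_{|\mu|\leq M}\big|\E_{|\nu|\leq M}\,e(\alpha\mu\nu)\big|\leq1$. The next lemma is the classical argument of Vinogradov and Korobov, as used in \cite{BS,Ko}.

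\begin{lemma}\label{lem:vin}
Let $d\geq2$ and $\tau,H\geq1$ be integers, let $s=d\tau$, and let $\varphi(x)=\sum_{j=1}^d\alpha_jx^j\in\mathbb R[x]$. Then
\[
\big|\E_{x_1,x_2\leq H}\,e(\varphi(x_1x_2))\big|^{4s^2}\leq(2s)^{O(ds)}H^{2d^2e^{-\tau/d}}\prod_{j=1}^d\Phi_{sH^j}(\alpha_j).
\]
Moreover:
\begin{enumerate}
\item[(i)] if $\alpha$ has exact denominator $r\leq M$, then $\Phi_M(\alpha)\leq2r^{-1/2}$;
\item[(ii)] if $p$ is prime, then $\E_{b\bmod p}\Phi_M(b/p)^2\leq2/p+2/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the double sum, and let $T(\boldsymbol\nu)=\sum_{x\leq H}e(\sum_j\alpha_j\nu_jx^j)$. Let $J(\boldsymbol\nu)\leq J$ count the solutions of the system with right-hand sides $\nu_j$, so that $\sum J(\boldsymbol\nu)=H^{2s}$. Two applications of H\"older's inequality give
\begin{align*}
|\Sigma|^{4s^2}&\leq\Big(H^{2s-1}\sum_{\boldsymbol\nu}J(\boldsymbol\nu)|T(\boldsymbol\nu)|\Big)^{2s}\leq H^{8s^2-4s}J\sum_{|\nu_j|\leq sH^j}|T(\boldsymbol\nu)|^{2s}\\
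&\leq H^{8s^2-4s}J^2\prod_{j=1}^d(2sH^j+1)^2\Phi_{sH^j}(\alpha_j).
\end{align*}
Now insert the bound for $J$.

For (i), each class mod $r$ holds a proportion at most $2/r$ of $[-M,M]$. So Cauchy's inequality and orthogonality give $\Phi_M(\alpha)^2\leq2\Pr(\nu\equiv\nu'\bmod r)\leq4/r$. For (ii), the same tools bound the average by $\Pr(p\mid\mu(\nu-\nu'))$.
\end{proof}

\section{Putting the pieces together}
We prove Theorem \ref{thm:unif} in the following form, which allows arbitrary periodic weights.

\begin{prop}\label{prop:main}
Let $y=N^{1-\epsilon}$. Let $q=q^*\prod_{p\in\mathcal S}p$, where $\mathcal S$ is a set of primes $p\leq y$ that do not divide $q^*$. Let
\[
a(n)=a_{q^*}(n)\,e(\phi(n))\prod_{p\in\mathcal S}b_p(n),
\]
where $a_{q^*}$ is non-degenerate, $\deg\phi\leq d_0$, and $b_p$ has type $(p,0)$. Then $\E_Ia\ll\min\{N,q^*\}^{-\eta}$, with $\eta$ as in each of the two cases of Theorem \ref{thm:unif}.
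\end{prop}

\begin{proof}[Deduction of Theorem \ref{thm:unif}]
If $g$ is not a polynomial, take $\mathcal S=\emptyset$. If $g$ is a polynomial, then $e(\lambda g(n)/q)$ either vanishes identically or can be absorbed into $e(\phi(n))$. We may assume that $q'>1$. Write $f_\pm=c_\pm F_\pm^{r_f}$ with $F_\pm$ of content $1$, so that $F=F_+/F_-$ has $r_F=1$. If $\psi$ mod $q'$ induces $\chi^{r_f}$, then
\begin{equation}\label{eq:induced}
\chi(f(n))=\chi(c_+)\overline{\chi(c_-)}\,\psi(F(n))\prod_{p|q,\ p\nmid q'}1_{p\nmid F_+(n)F_-(n)} .
\end{equation}
At most one prime in the product exceeds $y$, and dropping it changes $\E_Ia$ by $O(1/y)$. We are now in the setting of Proposition \ref{prop:main}, for a divisor of the original modulus. Passing to a divisor does not increase $u$, $K$, $P^*$ or the radical.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} in case (a)]
Put $V=\min\{N,q^*\}^{\epsilon/100}$, so that
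\[
q^*\geq V^{100},\qquad N^\epsilon\geq V^{100},\qquad \log q^*\ll u\log V .
\]
Let $C$ be a large constant. Below, the exponents in $\Lambda^{O(1)}$ do not depend on $C$. As $\Lambda\geq2$, it suffices to prove that $\E_Ia\ll V^{-\Lambda^{-2C}}$. So we may assume that $\log V\geq\Lambda^{2C}$. Suppose, for a contradiction, that $|\E_Ia|\geq1/X$, where $X=\lceil V^{\Lambda^{-C}}\rceil$.

We choose a divisor $Q$ of $q^*$ with $(Q,q^*/Q)=1$, using the first of the following cases that applies. Let $q_2$ be the product of the $p^m\|q^*$ with $m\geq2$.
\begin{enumerate}
\item[1.] A prime $p>y$ divides $q^*$. Take $Q=p$; note that $p\|q^*$ and $p\leq y^2$.
\item[2.] Some $p^m\|q_2$ exceeds $V^{10}$. Take $Q=p^m$.
\item[3.] We have $q_2>V^{10}$. Take $Q|q_2$ with $V^{10}<Q\leq V^{20}$.
\item[4.] Otherwise $q^*/q_2\geq V^{90}$ is squarefree, and the primes up to $\log V$ have product at most $V^2$. Take $Q|q^*/q_2$ with $V<Q\leq y$ and with all prime factors exceeding $\log V$. (Use one prime above $V$ if there is one, and otherwise a product in $(V,V^2]$.)
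\end{enumerate}

We remove all the factors of $a$ other than $a_Q$ by Lemma \ref{lem:group} and Proposition \ref{prop:elim}, with $k_0=\max\{d_0,D+1\}$. The $b_p$ have type $(p,0)$. In cases 1--3 we give the other factors the types in Corollary \ref{cor:type}. In case 4 we give $a_{q_2}$ the type $(q_2,0)$, and each remaining $a_p$ the type $(p,0)$.

Since $\log\rad(q)\ll K\log N$, in every case $L\leq\Lambda^{O(1)}$. Hence $X\geq8L^2$, $Y=X^{L^4}\leq V^{\Lambda^{-C/2}}$ and $8yY\leq N$. We obtain a scheme $\D$, coprime to $Q$ and plain in case 4, with
\[
|\E_I\,a_Q^\D|\geq V^{-\Lambda^{-C/2}} .
\]
For $C$ large this contradicts the following bound, which we now prove in each case:
\begin{equation}\label{eq:goal}
|\E_I\,a_Q^\D|\leq V^{-1/\Lambda^{O(1)}} .
\end{equation}
We use freely that $\exp(\Lambda^{O(1)})$ is negligible beside $V^{1/\Lambda^{O(1)}}$.

\emph{Case 1.} Here $p>DLY$. Proposition \ref{prop:prime} and completion of the sum give
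\[
\E_I\,a_p^\D\ll L\sqrt p\,\Big(\frac1p+\frac{\log p}N\Big)\ll LN^{-\epsilon}\log N .
\]

\emph{Case 4.} By Proposition \ref{prop:prime}, the mean of $a_p^\D$ over a period is at most $p^{-1/4}$ in modulus for each $p|Q$ with $p\nmid\Pi$. As $|\Pi|\leq Y$, we get $|\E_Ia_Q^\D|\leq(Y/Q)^{1/4}+2Q/N\leq V^{-1/5}$.

In the other two cases we choose $w$ as in Lemma \ref{lem:post} and an index $j\ll u$. Proposition \ref{prop:content} gives $A$ and $B$ with $(Q,\cont A)\leq V^{1/4}$ and degrees at most $\Delta:=DLj\leq\Lambda^{O(1)}$. If $(B(n),Q)>1$ then $a_Q^\D$ vanishes on $n+w\Z$, so we ignore such $n$. For the other $n$,
\[
a_Q^\D(n+wh)=a_Q^\D(n)\,e(\varphi_n(h)),
\]
where the coefficient of $h^j$ in the polynomial $\varphi_n$ is
\[
\alpha_j(n)=\frac1Q\Big(\frac{w^jA(n)}{jB(n)}\bmod Q\Big).
\]

\emph{Case 3.} Take $w=4\prod_{p^m\|Q}p^{\lceil m/2\rceil}$ and $j=1$. Then $w^i/i\equiv0\pmod Q$ for all $i\geq2$, so $\varphi_n$ is linear. Let $r=Q/(Q,w)$. Then $r\geq Q^{1/3}/4\geq V^3$ and $wr\leq4Q$. The average of $e(\varphi_n(h))$ over $1\leq h\leq r$ vanishes unless $r|A(n)$. Lemma \ref{lem:count} gives
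\[
|\E_Ia_Q^\D|\leq2\Delta V^{-1/\Delta^2}+8Q/N .
\]

\emph{Case 2.} If $p>V$, take $w=p$, $j=m-1$ and $d=2m$. If $p\leq V$, let $w\leq V^2$ be the least power of $p$ above $V$, choose $j\geq1$ with $w\leq Q/w^j<w^2$, and take $d=2j+4$. Either way $\deg\varphi_n\leq d\ll u$ and $w\leq y$.

Let $H=\lfloor V^5\rfloor$, and shift $n$ by $wx_1x_2$ with $x_1,x_2\leq H$. This costs at most $1/V$. Lemma \ref{lem:vin}, with $\tau=10d^2$, $s=d\tau$ and $M=sH^j$, gives
\[
\big|\E_{x_1,x_2}\,e(\varphi_n(x_1x_2))\big|^{4s^2}\leq V^{1/10}\,\Phi_M(\alpha_j(n)).
\]
By H\"older's inequality, \eqref{eq:goal} follows if, after discarding a proportion $V^{-1/\Lambda^{O(1)}}$ of the $n\in I$, we have
\begin{equation}\label{eq:phi}
\frac1N\sum_n\Phi_M(\alpha_j(n))\leq V^{-1/5}.
\end{equation}

Suppose that $p>V$. Then $\alpha_j(n)=b/p$, where $A(n)\equiv bjB(n)\pmod p$. For each $b$ the polynomial $A-bjB$ is non-zero mod $p$. For $b\equiv0$ this is because $p\nmid\cont A$, and otherwise because $\deg A<\deg B$ and $p\nmid j\lc B$. So each $b$ arises from at most $\Delta$ classes $n$ mod $p$. As $N\geq p$, Lemma \ref{lem:vin}(ii) shows that the left side of \eqref{eq:phi} is $\ll\Delta V^{-1/2}$.

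Suppose that $p\leq V$, and let $r\leq w$ be the least power of $p$ with $r\geq V^{1/2}$. By Lemma \ref{lem:count} we may discard the $n$ with $r|A(n)$. For the others, the denominator of $\alpha_j(n)$ lies between $V^{1/2}$ and $jV^4\leq M$. So $\Phi_M(\alpha_j(n))\leq2V^{-1/4}$ by Lemma \ref{lem:vin}(i). This proves \eqref{eq:phi}, and completes case (a).
\end{proof}

\section{Moduli with a small radical}

\begin{proof}[Proof of Proposition \ref{prop:main} in case (b)]
If $u$ is bounded then so is $\Lambda$, and case (a) applies. So assume that $u$ is large. Then $q^*\geq N^{u-1}\geq N$. We may also assume that $\log N\geq u^2$, as the claim is trivial otherwise. Put
\[
U=\lceil4u/\epsilon\rceil,\qquad d=2U,\qquad H=\lfloor N^{\epsilon/4}\rfloor,\qquad w=4\prod_{p^m\|q}p^{\lceil m/U\rceil}.
\]
Then $w\leq4\rad(q)q^{1/U}\leq4N^{1-3\epsilon/4}$, so shifting by $wx_1x_2$ with $x_1,x_2\leq H$ costs $O(N^{-\epsilon/4})$.

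If $a(n)=0$ then $a$ vanishes on $n+w\Z$. Otherwise Lemma \ref{lem:post} gives $a(n+wh)=a(n)e(\sum_{j\leq d}\alpha_jh^j)$, where
\[
\alpha_j=\frac1{q^*}\Big(\frac{w^j}jG^{[j-1]}(n)\bmod q^*\Big)\qquad\text{for }j>d_0 .
\]
Let $\rho_j$ be the denominator of $\alpha_j$, and let $Q_j=q^*/(q^*,w^j)$. Then $Q_{j+1}|Q_j$, $Q_{j+1}\geq Q_j/N$ and $Q_U=1$. Let $\theta=\epsilon/40$. The $j$ with
\[
N^{\theta u}\leq Q_j\leq N^{2\theta u}
\]
form an interval $\mathcal J$ of at least $\theta u-1$ integers. Since $Q_j\geq N^{u-1-j}$, we have $\mathcal J\subset[u/2,U]$. For $j\in\mathcal J$ it follows that $\rho_j\leq jQ_j\leq dH^j$.

Take $D$ consecutive elements $j$ of $\mathcal J$, and let $t$ be the greatest common divisor of $q^*$ and the corresponding $G^{[j-1]}(n)$. Then $t\leq e^{O(u)}$ by Lemma \ref{lem:consec}. For each $p|q^*$ we have $v_p(\rho_j)\geq v_p(Q_j)-v_p(G^{[j-1]}(n))$. Choosing the best $j$ for each $p$, we see that these $D$ denominators have product at least $N^{\theta u}/t\geq N^{\theta u/2}$.

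There are at least $\theta u/(2D)$ disjoint such blocks in $\mathcal J$. So for $s\geq d$, Lemma \ref{lem:vin}(i) gives
\[
\prod_{j\leq d}\Phi_{sH^j}(\alpha_j)\leq2^dN^{-\theta^2u^2/(8D)} .
\]
Take $\tau=C_1d$, with the integer constant $C_1$ so large that $H^{2d^2e^{-C_1}}\leq N^{\theta^2u^2/(16D)}$. Then $s=C_1d^2\asymp u^2$, and $(2s)^{O(d/s)}\ll1$. Lemma \ref{lem:vin} bounds each double average by $O(N^{-c/u^2})$ for some constant $c>0$, and the result follows.
\end{proof}

\section{Polynomial $g$, and the corollaries}
We use Weyl's inequality \cite[Lemma 2.4]{Va}. If $\varphi$ has degree $k\geq2$ and its leading coefficient has exact denominator $r$, then
\[
\sum_{n\leq M}e(\varphi(n))\ll M^{1+o(1)}\big(r^{-1}+M^{-1}+rM^{-k}\big)^{2^{1-k}} .
\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
Here $K\leq u\leq1/\delta$ and $\min\{N,q^*\}\geq(q^*)^\delta$. So Theorem \ref{thm:unif}(a) gives everything, except when $g$ is a polynomial of degree $k$ with $N^k\geq q^{1+\epsilon}$. In that case $k\geq2$. Let $\theta=\epsilon/(10k)$. Theorem \ref{thm:unif}(a) still suffices if $q'>q^\theta$, so assume that $q'\leq q^\theta$.

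Use \eqref{eq:induced}, with $F=1$ if $f$ is constant. By inclusion--exclusion our sum is at most
\[
\sum_{\substack{t|\rad(q)\\(t,q')=1}}\ \sum_{\substack{b\bmod tq'\\ t|F_+(b)F_-(b)}}\bigg|\sum_{\substack{n\in I\\ n\equiv b\bmod tq'}}e\Big(\frac{g(n)}q\Big)\bigg|
\]
in modulus. There are $q^{o(1)}$ values of $t$, and at most $q'q^{o(1)}$ values of $b$ for each. The terms with $t>q^\theta$ contribute at most $q^{o(1)}(Nq^{-\theta}+q')\ll Nq^{-\theta/2}$.

For $t\leq q^\theta$ the inner sum either vanishes or is a Weyl sum of length $M\asymp N/(tq')$, with $M^k\gg q^{1+4\epsilon/5}$. Its leading coefficient has denominator $r$ with $q^{1-\epsilon/5}\ll r\leq q$. So it is $\ll Mq^{-c}$ for some $c>0$, and these terms contribute at most $Nq^{-c+o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
If $q'\geq N^{1/2}$, apply Theorem \ref{thm:main}. Otherwise inclusion--exclusion in \eqref{eq:induced} bounds the sum by $2^{\omega(q)}q'\ll N^{2/3}$.
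\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
By concavity of the logarithm,
\[
K\log N\leq\log\rad(q)\,\log\Big(\frac{2\log q}{\log\rad(q)}\Big).
\]
So $K\leq c\log\log q$ and $u\leq(\log q)^c$. If $c$ is small and $N$ is large, then $\Lambda^C\leq(\log N)^\epsilon$. Now apply Theorem \ref{thm:unif}(a).
\end{proof}

\section{The Burgess range}
We use Burgess's shifts $n+vb$ (see \cite{Bu} and \cite[Chapter 12]{IK}), and remove the smooth part of the modulus by differencing in the short variable $b$.

\begin{proof}[Proof of Theorem \ref{thm:burgess}]
Replace $y$ by $\max\{y,N^\epsilon\}$, and move the primes $p\leq y$ from $Q$ into $r$. Now
\[
N^\epsilon\leq y\leq N^{1-\epsilon},\qquad Q^{1/2}y\leq N^{2-\epsilon},
\]
and $Q$ has $O(1)$ prime factors, each exceeding $y$. If $Q\leq N^{2-\epsilon/2}$ then $P^*(q)\leq N^{1-\epsilon/4}$, and Theorem \ref{thm:unif}(a) applies. So assume that $Q>N^{2-\epsilon/2}$. Put $H=\lfloor yN^{\epsilon/4}\rfloor$ and $W=N^{1-\epsilon/2}/y$, so that
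\begin{equation}\label{eq:NW}
HW\leq N^{1-\epsilon/4},\qquad Q^{1/2}N^{\epsilon/2}\leq NW<Q/2 .
\end{equation}

Let $a(n)=\chi(n)e(\phi(n))$ and $X=\lceil N^\eta\rceil$ with $\eta$ small, and suppose that $|\E_Ia|\geq3/X$. At least $W/2$ integers $v\leq W$ are coprime to $Q$. Shifting by $vb$, we find $\gg NW/X$ pairs $(n,v)$, with $n\in I$ and such a $v$, for which $|\E_{b\leq H}\,a(n+vb)|\geq1/X$. Let $\xi\equiv n/v\pmod Q$. Then
\[
a(n+vb)=\chi_Q(v)\,\chi_Q(\xi+b)\,e(\phi(n+vb))\prod_{p^m\|r}\chi_{p^m}(n+vb).
\]
As functions of $b$, the last factors have the types in Corollary \ref{cor:type}, whatever $n$ and $v$ are. Apply Lemma \ref{lem:group} and Proposition \ref{prop:elim} on $[1,H]$. Here $L\ll1$, so $Y=N^{O(\eta)}$ and $8yY\leq H$. There are at most $Y^2$ possible schemes, so a single scheme $\D$, coprime to $Q$, satisfies
\begin{equation}\label{eq:large}
\big|\E_{b\leq H}\,\chi_Q^\D(\xi+b)\big|\geq1/Y
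\end{equation}
for $\gg NW/Y^3$ pairs $(n,v)$.

For fixed $v,v'$, the congruence $nv'\equiv n'v\pmod Q$ with $n,n'\in I$ determines the integer $nv'-n'v$, by \eqref{eq:NW}. So it has at most $1+N(v,v')/\max\{v,v'\}$ solutions, and there are $\ll NW\log N$ solutions in all. By Cauchy's inequality, \eqref{eq:large} holds for $\gg NW/(Y^6\log N)$ distinct $\xi$ mod $Q$.

Let $\ell=\lceil2/\epsilon\rceil$. We claim that
\begin{equation}\label{eq:moment}
\sum_{\xi\bmod Q}\big|\E_{b\leq H}\,\chi_Q^\D(\xi+b)\big|^{2\ell}\ll Q^{1/2}.
\end{equation}
For $p|Q$, let $E$ be the indicator function of $0\in\overline{\mathbb F}_p$, with values modulo a prime dividing the order of $\chi_p$. By Lemma \ref{lem:gap}, $\D E$ has non-empty support $\mathcal A_p$, and $|\mathcal A_p|\leq L$. Expand \eqref{eq:moment} as an average over $b_1,\dots,b_{2\ell}$. Join $i\neq j$ by an edge if $b_i-b_j\in\mathcal A_p-\mathcal A_p$ mod $p$.

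If this graph has an isolated vertex, then $\sum_i(-1)^i\D E(x+b_i)$ is not identically zero. So the sum over $\xi$ mod $p$ is $\ll\sqrt p$ by \eqref{eq:weil}. Otherwise the graph contains a forest with at least $\ell$ edges, and this happens for a proportion $\ll(1/p+1/H)^\ell\ll N^{-2}$ of the tuples. By the Chinese Remainder Theorem the left side of \eqref{eq:moment} is $\ll Q^{1/2}+QN^{-2}$. As $Q\leq N^4$, this proves the claim.

Therefore $NW\ll Y^{2\ell+6}Q^{1/2}\log N$, which contradicts \eqref{eq:NW} if $\eta$ is small enough.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BS} W. D. Banks and I. E. Shparlinski, \emph{Bounds on short character sums and $L$-functions for characters with a smooth modulus}, arXiv:1605.07553.
\bibitem{Bu} D. A. Burgess, \emph{On character sums and $L$-series}, Proc. London Math. Soc. (3) 12 (1962), 193--206.
\bibitem{Ch} M.-C. Chang, \emph{Short character sums for composite moduli}, J. Anal. Math. 123 (2014), 1--33; arXiv:1201.0299.
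\bibitem{CG} T. Cochrane and A. Granville, \emph{Mixed character sums modulo prime powers}, arXiv:2604.02614.
\bibitem{CGZ} T. Cochrane, A. Granville and J. Zheng, \emph{Mixed incomplete character sums of rational functions with smooth moduli}, arXiv:2601.10927.
\bibitem{CP} T. Cochrane and C. Pinner, \emph{Using Stepanov's method for exponential sums involving rational functions}, J. Number Theory 116 (2006), 270--292.
\bibitem{Ga} P. X. Gallagher, \emph{Primes in progressions to prime-power modulus}, Invent. Math. 16 (1972), 191--201.
\bibitem{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic non-residues}, Progr. Math. 85, Birkh\"auser, 1990, 269--309.
\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978), 149--170.
\bibitem{HP} D. R. Heath-Brown and L. B. Pierce, \emph{Burgess bounds for short mixed character sums}, arXiv:1404.1677.
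\bibitem{Iw} H. Iwaniec, \emph{On zeros of Dirichlet's $L$ series}, Invent. Math. 23 (1974), 97--104.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Ka} A. A. Karatsuba, \emph{Basic analytic number theory}, Springer, 1993.
\bibitem{KS} S. V. Konyagin and T. Steger, \emph{On polynomial congruences}, Math. Notes 55 (1994), 596--600.
\bibitem{Ko} M. A. Korolev, \emph{Short Kloosterman sums to powerful modulus}, arXiv:1604.02300.
\bibitem{OA} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.
\bibitem{Po} A. G. Postnikov, \emph{On Dirichlet $L$-series with the character modulus equal to the power of a prime number}, J. Indian Math. Soc. 20 (1956), 217--226.
\bibitem{Va} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge Univ. Press, 1997.
\bibitem{We} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 204--207.
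\end{thebibliography}

\end{document}
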